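\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
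\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title{A sharp large sieve for projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11N35 (primary); 11G50, 14G05 (secondary)}

\begin{abstract}
We determine the optimal exponent in the large sieve problem for projective space over a number field. An arbitrary subset of $\P^n$ which omits a positive proportion of the residue classes modulo a positive proportion of the primes has $O(B^{n+\epsilon})$ points of height at most $B$. The classical large sieve gives the exponent $n+\frac12$. We also find the optimal exponents for sparser sets and for lopsided boxes, and give applications to equidistribution, Frobenius traces and thin sets.
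\end{abstract}

\maketitle

\thispagestyle{empty}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Sifted sets}
Let $k$ be a number field and let $H$ be the Weil height relative to $k$, so that $\P^n(k)$ has $\asymp B^{n+1}$ points of height at most $B$. Suppose that $S\subset\P^n(k)$ omits a positive proportion of the residue classes modulo a positive proportion of the primes. The large sieve shows that
\begin{equation}\label{eqn:Serre}
\#\{x\in S: H(x)\le B\}\ll B^{n+\frac12}\log B .
\end{equation}
This is how Serre \cite[Ch.~13]{Serre}, following Cohen \cite{Cohen}, bounded the number of points in a thin set, and Chan--Loughran--Rome \cite{CLR} have recently carried the argument over to weighted projective stacks. One passes to the affine cone and sieves there. In affine space no more than $B^{1/2}$ can be saved, as the squares show.

Serre asked whether a thin subset of projective space satisfies \eqref{eqn:Serre} with the exponent $n$. The improvements obtained for $n\ge2$ use the equations of the thin set, through either the determinant method or Deligne's bounds. Our main result is that the exponent $n$ holds for every sifted set, with no algebraic hypothesis at all. Write $S_\p$ for the image of $S$ in $\P^n(\F_\p)$, and put
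\[
\cL(B)=\exp\sqrt{\log B\log\log B},
\]
which is $O_\epsilon(B^\epsilon)$ for every $\epsilon>0$.

\begin{theorem}\label{thm:main}
Let $1\le s\le n$ be integers, let $\delta>0$ and let $S\subset\P^n(k)$ be any subset. Suppose that $\#S_\p\le(1-\delta)N\p^{s}$ for a set of primes $\p$ of positive lower density. Then for $B\ge16$ we have
\[
\#\{x\in S:H(x)\le B\}\ll B^{s}\cL(B)^{C},
\]
where $C$ depends only on $k$ and $n$.
\end{theorem}

\begin{remark}
The setting of \eqref{eqn:Serre} is $s=n$. The exponent $s$ is always optimal: take a linear subspace of dimension $s-1$ if $s\ge2$, and the squares on a line if $s=1$. A linear subspace of dimension $s$ shows that $1-\delta$ cannot be replaced by $1+o(1)$.
\end{remark}

The closest earlier result is Young's large sieve for rational numbers \cite{Young}, which gives the exponent $1+\epsilon$ on $\P^1(\Q)$. For $s=n\ge2$ and small $\delta$ we know of no previous improvement to the exponent in \eqref{eqn:Serre}. The larger sieve of Gallagher \cite{Gallagher}, and the inverse theorems of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Walsh}, are effective when most of the classes are omitted.

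We deduce Theorem \ref{thm:main} from a sieve for lopsided boxes. Let $d=[k:\Q]$ and put $\|x\|=\max_\iota|\iota(x)|^d$ for $x\in k$, where $\iota$ runs over the embeddings $k\to\CC$. For $\bB=(B_0,\dots,B_n)\in\R_{>0}^{n+1}$ let
\[
\cB(\bB)=\{\x\in\O_k^{n+1}: x_0\ne0,\ \|x_i\|\le B_i\text{ for all }i\},\qquad \vol\bB=B_0\cdots B_n .
\]

\begin{theorem}\label{thm:lopsided}
For each prime $\p$ let $\Omega_\p\subset\P^n(\F_\p)$ be a subset of density $\omega_\p$, and suppose that
\begin{equation}\label{eqn:density}
\liminf_{P\to\infty}\frac{\log P}{P}\sum_{N\p\le P}\omega_\p>0.
\end{equation}
Let $1\le B_0\le\dots\le B_n$ and $Q=\sqrt{B_0B_1}\ge16$. Then
\[
\#\{\x\in\cB(\bB):\x\bmod\p\notin\Omega_\p\text{ for all }\p\nmid x_0\}\ll\frac{B_0\cdots B_n}{\sqrt{B_0B_1}}\,\cL(Q)^C,
\]
where $C$ depends only on $k$ and $n$.
\end{theorem}

Up to the factor $\cL(Q)^C$ this is sharp for every box, as one sees by taking $x_0$ and $x_1$ to be squares. For $B_0=1$ it gives the square-root saving of the affine large sieve, and for a cube it saves a full side.

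\subsection{Equidistribution modulo primes}
Both theorems rest on the following large deviation estimate. For a function $f_\p$ on $\P^n(\F_\p)$ and $x\in\P^n(k)$, we write $f_\p(x)$ for its value at the reduction of $x$. We do the same for a vector $\x$ representing $x$.

\begin{theorem}\label{thm:deviations}
For each prime $\p$ let $f_\p:\P^n(\F_\p)\to\CC$ be any function of mean zero with $|f_\p|\le1$. Let $\bB$ and $Q$ be as in Theorem \ref{thm:lopsided}, let $P\ge2$ and let $\frac12\le\sigma\le1$. Then
\[
\#\Big\{\x\in\cB(\bB):\Big|\sum_{N\p\le P}f_\p(\x)\Big|\ge P^\sigma\Big\}
\ll\frac{\vol\bB}{Q^{2\sigma-1}}\,P^{n+1}Q^{C\frac{\log\log Q}{\log P}},
\]
where $C$ and the implied constant depend only on $k$ and $n$.
\end{theorem}

It follows that a set of rational points which is larger than a hyperplane by a power of $B$ is automatically equidistributed modulo most small primes.

\begin{corollary}\label{cor:equi}
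For every $\epsilon>0$ there is $A=A(k,n,\epsilon)$ with the following property. Let $B\ge16$, let $(\log B)^A\le P\le B^{1/A}$ and let $0<\eta\le1$. If $S\subset\P^n(k)$ is a set of at least $B^{n+\eta}$ points, all of height at most $B$, then
\[
\sum_{N\p\le P}\ \sum_{\xi\in\P^n(\F_\p)}\left|\frac{\#\{x\in S:x\bmod\p=\xi\}}{\#S}-\frac1{\#\P^n(\F_\p)}\right|\ll_{k,n,\epsilon}P^{1-\frac\eta2+\epsilon}.
\]
\end{corollary}

Next let $\ell$ be a prime number, let $\mathcal U\subset\P^n_{\O_k[1/\ell]}$ be a non-empty open subscheme, and let $\mathcal F$ be a lisse $\overline{\Q}_\ell$-sheaf on $\mathcal U$ which is pointwise pure of weight $w$. Fix an isomorphism $\overline{\Q}_\ell\cong\CC$. Let $\tr_\p$ be the function on $\P^n(\F_\p)$ which equals $N\p^{-w/2}$ times the trace of Frobenius on $\mathcal U(\F_\p)$, and is zero elsewhere. The Sato--Tate conjectures predict cancellation in sums of $\tr_\p(x)$ over primes, which is unknown for an individual $x$ in most families. We obtain a power saving outside a set which is hardly larger than a hyperplane.

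\begin{corollary}\label{cor:traces}
Suppose that $\mathcal F$ has no non-zero constant quotient on $\mathcal U_{\bar k}$. For every $\epsilon>0$ there is $A$ such that, for $B\ge16$, $(\log B)^A\le P\le B^{1/A}$ and $\frac12\le\sigma\le1$, we have
\[
\#\Big\{x\in\P^n(k):H(x)\le B,\ \Big|\sum_{N\p\le P}\tr_\p(x)\Big|\ge P^\sigma\Big\}\ll_{\mathcal F,\epsilon}B^{n+2-2\sigma+\epsilon}.
\]
\end{corollary}

\subsection{Application to thin sets}
Serre's question \cite[p.~178]{Serre} asks for the bound $B^n(\log B)^\gamma$ for a thin subset of $\P^n(k)$. For subvarieties this is the dimension growth problem, see Salberger \cite{Salberger}. For covers of degree at least $4$ it was proved by Buggenhout--Cluckers--Salberger--Santens--Vermeulen \cite{BCSSV}, who obtain the exponent $n-1+2/\sqrt{e}$ in degree $e\in\{2,3\}$. In these two degrees the exponent $n+\epsilon$ had been reached for special classes of covers, notably by Broberg \cite{Broberg} for cubic covers of the plane and by Heath-Brown--Pierce \cite{HBP} for smooth cyclic covers in large dimension. We refer to \cite{BPW} for a survey.

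Let $\ba\in\N^{n+1}$ and $|\ba|=a_0+\dots+a_n$, and let $H_\ba$ be the usual height on the weighted projective stack $\P(\ba)$ (see \S\ref{sec:WPS}). Chan--Loughran--Rome \cite{CLR} bound thin subsets of $\P(\ba)(k)$ with the exponent $|\ba|-\frac12\min_ia_i$, and ask whether $|\ba|-\min_ia_i+\epsilon$ is admissible.

\begin{corollary}\label{cor:thin}
For any thin subset $S\subset\P(\ba)(k)$ and $B\ge16$ we have
\[
\#\{x\in S:H_\ba(x)\le B\}\ll B^{|\ba|-1}\cL(B)^C,
\]
where $C$ depends only on $k$ and $\ba$. The question of Chan--Loughran--Rome has a positive answer for $\P(\ba)$ if and only if $\min_ia_i=1$.
\end{corollary}

For $\ba=(1,\dots,1)$ this gives Serre's exponent in all degrees, but not the power of $\log B$ which he asked for. We do not know whether the sieve hypothesis alone implies that much.

\begin{question}
Can $\cL(B)^C$ in Theorem \ref{thm:main} be replaced by a power of $\log B$?
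\end{question}

\subsection{The method}
For $n\ge2$ one cannot prove Theorem \ref{thm:main} by extending the usual large sieve bound to all moduli up to $B$, since that statement is false (Example \ref{ex:primes}). We work with moduli which are products of many small primes.

Take $k=\Q$ and a cube of side $B$. We bound the mean square of a product of $r$ sums $\sum_{p\approx P}f_p(\x)$, where $P^r$ is almost as large as $B$. Poisson summation leads to a dual sum of length $P^{2r}/B$. Normally the Chinese remainder theorem twists the Fourier transform at each prime by all the other primes. Our functions are invariant under scalars, so this twist disappears and the dual summand is again a product of $r$ factors. We majorise them by non-negative functions, estimate $n+1$ of them trivially, and apply Poisson summation again. The Fourier transform of $f_p$ is a sum over a hyperplane, and the trivial bound for this sum is exactly strong enough to close the induction.

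Recursions which combine a functional equation with positivity appear in Heath-Brown's quadratic large sieve \cite{HB}, in Young's work \cite{Young}, and in Huang's work on rational points near hypersurfaces \cite{Huang}. The use of smooth moduli to amplify information at small primes goes back to Linnik \cite{Linnik}.

\subsection{Conventions}
Throughout, $n\ge1$ and $m=n+1$. We write $N\q$ for the norm of an ideal and $\F_\p=\O_k/\p$. Inequalities between vectors are meant coordinatewise. In \S\ref{sec:theta}, \S\ref{sec:moments} and \S\ref{ss:deviations}, all constants depend only on $k$ and $n$. Elsewhere implied constants may also depend on the sieve data, but never on $B$ or $\bB$. By the finiteness of the class group and Dirichlet's unit theorem, a point of $\P^n(k)$ of height at most $B$ has a representative $\x\in\O_k^m$ with $\|x_i\|\ll B$ for all $i$.

\subsection{Structure of the paper}
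In \S\ref{sec:theta} we set up Poisson summation for homogeneous functions. The induction is carried out in \S\ref{sec:moments}, giving our main technical result (Theorem \ref{thm:moment}). In \S\ref{sec:sieve} we deduce Theorems \ref{thm:deviations}, \ref{thm:lopsided} and \ref{thm:main}, and then Corollaries \ref{cor:equi} and \ref{cor:traces}. Finally, \S\ref{sec:WPS} treats weighted projective stacks.

\section{Homogeneous functions and theta series}\label{sec:theta}

\subsection{Finite fields}
We take Fourier transforms with respect to the symmetric form
\[
\langle\x,\h\rangle=x_0h_1+x_1h_0+x_2h_2+\dots+x_nh_n.
\]
The exchange of the first two coordinates will give our boxes the same shape as their duals.

Let $\F$ be a field with $q$ elements and let $\psi$ be a non-trivial additive character of $\F$. A function $f:\F^m\to\CC$ is \emph{homogeneous} if $f(c\x)=f(\x)$ for all $c\in\F^\times$. In that case
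\[
\hat f(\h)=q^{-m/2}\sum_{\x\in\F^m}f(\x)\psi(\langle\x,\h\rangle)
\]
is homogeneous and does not depend on $\psi$. On homogeneous functions, $f\mapsto\hat f$ is a unitary involution which commutes with complex conjugation.

\begin{definition}
A homogeneous function $f$ is \emph{admissible} if $|f|\le1$, if $f(\x)=0$ whenever $x_0=0$, and if $\sum_{x_1\in\F}f(\x)=0$ for all values of the other coordinates.
\end{definition}

\begin{lemma}\label{lem:local}
Let $f$ be admissible. Then
\begin{enumerate}
\item $\hat f(\h)=0$ whenever $h_0=0$;
\item $|\hat f(\h)|^2\le4q^{n-1}$ for all $\h$;
\item $\sum_{h_1,\dots,h_n}|\hat f(\h)|^2\le2q^n$ for each value of $h_0$;
\item the Fourier transform of $|\hat f|^2$ has modulus at most $q^{m/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $h_0=0$ then $\langle\x,\h\rangle$ does not involve $x_1$, which gives (1). For (2) we may assume that $\h\ne0$. We sum over each line through the origin in turn. As $f(0)=0$ and $\sum_\x f(\x)=0$, we find that
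\[
\hat f(\h)=q^{1-m/2}\sum_{\xi\in\P^n(\F),\ \langle\xi,\h\rangle=0}f(\xi),
\]
and the sum has at most $2q^{n-1}$ terms. Parseval's identity gives $\sum_\h|\hat f(\h)|^2\le q^m$, whence (4). By homogeneity the sum in (3) is the same for all $h_0\ne0$, so it is at most $q^m/(q-1)\le2q^n$.
\end{proof}

\subsection{Theta series}
To deal with units and non-principal primes we average over idele classes. Let $\mathbf A_k^1$ be the group of ideles $t=(t_\infty,t_f)$ of norm one, and give the compact group $\mathbf A_k^1/k^\times$ its Haar probability measure. Let $\Delta$ be the absolute value of the discriminant of $k$. On $k_\infty=k\otimes\R$ we use the Euclidean norm $|z|^2=\sum_\iota|\iota(z)|^2$. For $\bB\in\R_{>0}^m$ and $\mathbf z\in k_\infty^m$ put
\[
w_\bB(\mathbf z)=\exp\Big(-\pi\Delta^{-1/d}\sum_{i=0}^nB_i^{-2/d}|z_i|^2\Big).
\]
We regard a function $\phi$ on $(\O_k/\q)^m$ as a function on $\widehat\O_k^m$, and extend it by zero to vectors of finite adeles. Define
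\[
\Theta(\phi;\bB)=\int_{\mathbf A_k^1/k^\times}\ \sum_{\x\in k^m,\ x_0\ne0}\phi(t_f\x)\,w_\bB(t_\infty\x)\,\mathrm dt .
\]
This is linear in $\phi$. If $\phi\ge0$ then it is non-negative and non-decreasing in each $B_i$.

\begin{lemma}\label{lem:lower}
If $\phi\ge0$ is invariant under $\widehat\O_k^\times$, then $\sum_{\x\in\cB(\bB)}\phi(\x)\ll\Theta(\phi;\bB)$.
\end{lemma}

\begin{proof}
The conditions $t_f\in\widehat\O_k^\times$ and $\max_\iota|\iota(t_\infty)|<2$ define a non-empty open subset of $\mathbf A_k^1$, whose image in the quotient has positive measure. For such $t$ and for $\x\in\cB(\bB)$ we have $\phi(t_f\x)=\phi(\x)$ and $w_\bB(t_\infty\x)\gg1$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $\q$ be a product of $j\ge0$ distinct primes and let $f_\p$ be admissible on $\F_\p^m$ for each $\p\mid\q$. If $B_0>0$ and $B_1,\dots,B_n\ge N\q/8$, then
\[
\Theta\Big(\prod_{\p\mid\q}|\hat f_\p|^2;\bB\Big)\ll2^j\vol\bB .
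\]
In particular $\Theta(1;\bB)\ll\vol\bB$ whenever $B_1,\dots,B_n\ge1$.
\end{lemma}

\begin{proof}
Fix $t\in\mathbf A_k^1$. If $y\in k^\times$ and $t_fy\in\q\widehat\O_k$, then the product formula gives $|t_\infty y|\ge N\q^{1/d}$. So when $t_fx$ is confined to one class modulo $\q$, a ball of radius $\rho$ contains $O(1+\rho^d/N\q)$ of the points $t_\infty x$. Similarly, for every $\rho>0$ there are $O(\rho^d)$ non-zero $x$ with $t_fx\in\widehat\O_k$ and $|t_\infty x|\le\rho$.

It follows that the Gaussian in $x_0\ne0$ has sum $O(B_0)$, and that for $i\ge1$ the Gaussian in $x_i$ has sum $O(B_i/N\q)$ over each class. For fixed $x_0$, Lemma \ref{lem:local}(3) bounds the sum of $\prod|\hat f_\p|^2$ over the classes of the other coordinates by $2^jN\q^n$. The lemma follows.
\end{proof}

\subsection{Poisson summation}
Let $\q$ be squarefree. By a \emph{product of level $\q$} we mean a function $\phi=\prod_{\p\mid\q}g_\p$, where each $g_\p:\F_\p^m\to\CC$ is homogeneous and where, for at least one $\p$, both $g_\p$ and $\hat g_\p$ vanish on the hyperplane $x_0=0$. We put $\hat\phi=\prod_{\p\mid\q}\hat g_\p$ and
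\[
\bB^*=(B_1^{-1},B_0^{-1},B_2^{-1},\dots,B_n^{-1}).
\]

\begin{lemma}\label{lem:poisson}
If $\phi$ is a product of level $\q$, then
\[
\Theta(\phi;\bB)=\frac{\vol\bB}{N\q^{m/2}}\,\Theta(\hat\phi;N\q\cdot\bB^*).
\]
\end{lemma}

\begin{proof}
We use the standard additive character $\psi=\prod_v\psi_v$ of the adeles and the self-dual measures, as in \cite{Tate}. Let $\mathfrak d$ be the different. Choose $u\in\mathbf A_k^1$ such that $u_f$ generates $\mathfrak d\q$ and $u_\infty$ is the real number $(\Delta N\q)^{1/d}$.

The ring $\widehat\O_k$ has measure $\Delta^{-1/2}$, and for $\p\mid\q$ the map $a\mapsto\psi_\p(a/u_\p)$ induces a non-trivial character of $\F_\p$. As $\hat g_\p$ is independent of the choice of character, the Fourier transform of $\phi$ on the finite adeles is $(\Delta N\q)^{-m/2}\hat\phi(u_f\h)$. The Fourier transform of $w_\bB$ is $\Delta^{m/2}(\vol\bB)\,w_{N\q\cdot\bB^*}(u_\infty\h)$. So for $t\in\mathbf A_k^1$ and $t'=u/t$, Poisson summation gives
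\[
\sum_{\x\in k^m}\phi(t_f\x)w_\bB(t_\infty\x)=\frac{\vol\bB}{N\q^{m/2}}\sum_{\h\in k^m}\hat\phi(t'_f\h)\,w_{N\q\cdot\bB^*}(t'_\infty\h).
\]
The terms with $x_0=0$ or $h_0=0$ vanish. Now integrate over $t$, noting that $t\mapsto t'$ preserves the measure.
\end{proof}

The dual box depends on the level. The next lemma removes this dependence.

\begin{lemma}\label{lem:separation}
Let $(\phi_\alpha)$ be a finite family of products whose levels $\q_\alpha$ satisfy $M\le N\q_\alpha\le8M$. Then
\[
\Big|\Theta\Big(\sum_\alpha\phi_\alpha;\bB\Big)\Big|\ll\frac{\vol\bB}{M^{m/2}}\,\sup_{\tau\in\R}\Theta\Big(\Big|\sum_\alpha N\q_\alpha^{i\tau}\hat\phi_\alpha\Big|;16M\bB^*\Big).
\]
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ which is supported on $[\frac12,9]$ and equals $1$ on $[1,8]$. For $y\ge0$ put $G_y(v)=\chi(v)v^{-m/2}\exp(-yv^{-2/d})$. This function and its first two derivatives are
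\[
\ll(1+y)^2\exp(-9^{-2/d}y)\ll\exp(-16^{-2/d}y).
\]
Fourier inversion in $\log v$ therefore gives
\[
G_y(v)=\int_\R c_y(\tau)v^{i\tau}\,\mathrm d\tau,\qquad c_y(\tau)\ll\frac{\exp(-16^{-2/d}y)}{1+\tau^2}.
\]
If $y=-\log w_{M\bB^*}(\mathbf z)$, then
\[
N\q_\alpha^{-m/2}w_{N\q_\alpha\cdot\bB^*}(\mathbf z)=M^{-m/2}G_y(N\q_\alpha/M),\qquad\exp(-16^{-2/d}y)=w_{16M\bB^*}(\mathbf z).
\]
We insert this into Lemma \ref{lem:poisson}, take the sum over $\alpha$ inside and apply the triangle inequality.
\end{proof}

\section{A moment estimate beyond the square root}\label{sec:moments}

In this section we fix an integer $r\ge1$ and real numbers $P\ge2$ and $\lambda\ge1$. No constant will depend on them. For $X>0$ put
\[
\bb(X)=(X/\lambda,\ \lambda X,\ X,\dots,X)\in\R_{>0}^m.
\]
Then $\vol\bb(X)=X^m$, and $\bB\ge\bb(X)$ implies that $\bB^*\le\bb(1/X)$.

\begin{definition}\label{def:block}
A \emph{block} is a set $\cP$ of at most $P$ primes, all satisfying $P\le N\p\le(1+1/r)P$, together with an admissible function $f_\p$ on $\F_\p^m$ for each $\p\in\cP$. To a block we attach the real-valued functions
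\[
D=\frac1P\sum_{\p\in\cP}|f_\p|^2,\qquad T=\frac1P\sum_{\substack{\p,\p'\in\cP\\\p\ne\p'}}f_\p\overline{f_{\p'}},\qquad W=\frac1P\Big|\sum_{\p\in\cP}f_\p\Big|^2+D=T+2D.
\]
We define $D^*$, $T^*$ and $W^*$ in the same way, with $\hat f_\p$ in place of $f_\p$. Blocks are \emph{disjoint} if no prime belongs to two of them.
\end{definition}

The aim of this section is to prove the following.

\begin{theorem}\label{thm:moment}
There is a constant $C_0=C_0(k,n)$ such that, for any $r$ disjoint blocks and any $\bB\ge\bb(P^{r+n})$, we have
\[
\sum_{\x\in\cB(\bB)}W_1(\x)\cdots W_r(\x)\le(C_0r)^r\vol\bB .
\]
\end{theorem}

We begin with some simple observations. A product of $\nu\le2r$ primes taken from blocks has norm in $[P^\nu,8P^\nu]$, since $(1+1/r)^{2r}<8$. By the definitions and Lemma \ref{lem:local}(2),
\begin{equation}\label{eqn:sup}
0\le D\le1,\qquad0\le W\ll P,\qquad0\le W^*\ll P^n.
\end{equation}
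For $\tau\in\R$, replacing each $f_\p$ by $N\p^{i\tau}f_\p$ gives another block, whose functions we denote by $W_\tau$ and $W^*_\tau$. We have
\begin{equation}\label{eqn:twist}
\begin{split}
\frac1P\Big|\sum_{\p\ne\p'}N(\p\p')^{i\tau}f_\p\overline{f_{\p'}}\Big|
&\le\frac1P\Big|\sum_\p N\p^{i\tau}f_\p\Big|\,\Big|\sum_\p N\p^{-i\tau}f_\p\Big|+D\\
&\le(W_\tau W_{-\tau})^{1/2},
\end{split}
\end{equation}
by Cauchy's inequality. The same holds with $\hat f_\p$, $D^*$ and $W^*$.

We prove Theorem \ref{thm:moment} together with a dual statement. For $0\le j\le r$, let $U_j$ be the least number such that, for any $j$ disjoint blocks,
\begin{align}
\Theta(W_1\cdots W_j;\bB)&\le U_j\vol\bB\qquad\text{for all }\bB\ge\bb(P^{j+n}),\label{eqn:primal}\\
\Theta(W_1^*\cdots W_j^*;\bB)&\le U_j\vol\bB\qquad\text{for all }\bB\ge\bb(P^{j+1}).\label{eqn:dual}
\end{align}
It is finite by \eqref{eqn:sup} and Lemma \ref{lem:diagonal}. We put $U_j=1$ for $j<0$.

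Poisson summation will produce boxes which are slightly too small for these estimates. We compensate by discarding $m$ blocks.

\begin{lemma}\label{lem:discard}
For any $l$ disjoint blocks, where $1\le l\le r$, we have
\begin{align*}
\Theta(W_1\cdots W_l;\bb(16P^{l-1}))&\ll P^{ml}U_{l-m},\\
\Theta(W_1^*\cdots W_l^*;\bb(16P^{l-n}))&\ll P^{ml}U_{l-m}.
\end{align*}
\end{lemma}

\begin{proof}
Suppose that $l\ge m$, and estimate $m$ of the factors by \eqref{eqn:sup}. Since $l-1=(l-m)+n$ and $l-n=(l-m)+1$, we may apply \eqref{eqn:primal} and \eqref{eqn:dual} to the remaining $l-m$ factors. The two quantities are thus
\[
\ll P^m\cdot P^{m(l-1)}U_{l-m}\qquad\text{and}\qquad\ll P^{mn}\cdot P^{m(l-n)}U_{l-m}
\]
respectively, as required.

If $l\le n$, we estimate every factor by \eqref{eqn:sup}, enlarge the second box to $\bb(16)$ and use Lemma \ref{lem:diagonal}. This gives $O(P^{l+m(l-1)})$ and $O(P^{nl})$, both of which are $O(P^{ml})$.
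\end{proof}

\begin{lemma}\label{lem:recursion}
There is a constant $C_1=C_1(k,n)\ge1$ such that for $0\le j\le r$ we have
\[
U_j\le C_1\Big(4^j+\sum_{l=1}^j\binom jl2^{j-l}U_{l-m}\Big).
\]
\end{lemma}

\begin{proof}
Take $j$ disjoint blocks. For $I\subset\{1,\dots,j\}$ we write $T_I=\prod_{\nu\in I}T_\nu$, and likewise for the other functions attached to the blocks and to their twists.

We first consider \eqref{eqn:primal}, so let $\bB\ge\bb(P^{j+n})$. As $0\le W_\nu\le T_\nu+2$, we have
\[
\Theta(W_1\cdots W_j;\bB)\le\sum_I2^{j-\#I}\,\Theta(T_I;\bB).
\]
The empty set contributes $O(2^j\vol\bB)$ by Lemma \ref{lem:diagonal}. Let $\#I=l\ge1$. Since the blocks are disjoint, expanding $T_I$ expresses it as a sum of products whose levels have $2l$ prime factors. We apply Lemma \ref{lem:separation} with $M=P^{2l}$, noting that $16M\bB^*\le\bb(16P^{l-n})$. The twisted sum of the transforms factors over the blocks, so by \eqref{eqn:twist} its modulus is at most
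\[
(W^*_{I,\tau}W^*_{I,-\tau})^{1/2}\le\tfrac12(W^*_{I,\tau}+W^*_{I,-\tau}).
\]
Lemma \ref{lem:discard} now gives
\[
|\Theta(T_I;\bB)|\ll\frac{\vol\bB}{P^{ml}}\sup_\tau\Theta(W^*_{I,\tau};\bb(16P^{l-n}))\ll U_{l-m}\vol\bB .
\]
Summing over $I$ gives a bound of the required form.

For \eqref{eqn:dual}, let $\bB\ge\bb(P^{j+1})$. The functions $D^*_\nu$ need not be $O(1)$, so we use the exact expansion
\[
\Theta(W_1^*\cdots W_j^*;\bB)=\sum_I2^{j-\#I}\,\Theta(T^*_ID^*_{I^c};\bB).
\]
The function $D_1^*\cdots D_j^*$ is $P^{-j}$ times a sum of at most $P^j$ functions of the kind in Lemma \ref{lem:diagonal}, each with $N\q\le8P^j$. Hence the empty set contributes $O(4^j\vol\bB)$.

Let $\#I=l\ge1$. Then $T_I^*D^*_{I^c}$ is a sum of products whose levels have $2l+(j-l)$ prime factors. We apply Lemma \ref{lem:separation} with $M=P^{j+l}$, noting that $16M\bB^*\le\bb(16P^{l-1})$. Again the twisted sum of the transforms factors over the blocks. The transform of $\hat f_\p$ is $f_\p$, so by \eqref{eqn:twist} the blocks in $I$ contribute at most $\frac12(W_{I,\tau}+W_{I,-\tau})$. By Lemma \ref{lem:local}(4), the other blocks contribute at most
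\[
\prod_{\nu\notin I}\Big(\frac1P\sum_{\p\in\cP_\nu}N\p^{m/2}\Big)\le\big((1+1/r)P\big)^{m(j-l)/2}\ll P^{m(j-l)/2}.
\]
Since $M^{-m/2}P^{m(j-l)/2}=P^{-ml}$, Lemma \ref{lem:discard} gives
\[
|\Theta(T_I^*D^*_{I^c};\bB)|\ll\frac{\vol\bB}{P^{ml}}\sup_\tau\Theta(W_{I,\tau};\bb(16P^{l-1}))\ll U_{l-m}\vol\bB .
\]
Summing over $I$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
Put $\Lambda=12C_1r$. We show by induction that $U_j\le C_1\Lambda^j$ for $0\le j\le r$. For $j=0$ this is Lemma \ref{lem:recursion}. For $j\ge1$, the induction hypothesis gives $U_{l-m}\le C_1\Lambda^{l-1}$ whenever $1\le l\le j$. As $(1+2/\Lambda)^j\le8$, we obtain
\[
U_j\le C_1\big(4^j+C_1\Lambda^{-1}(\Lambda+2)^j\big)\le C_1\Lambda^j\,\frac{4+8C_1}{\Lambda}\le C_1\Lambda^j .
\]
The theorem follows from \eqref{eqn:primal} with $j=r$ and Lemma \ref{lem:lower}.
\end{proof}

\section{Sifted sets in projective space}\label{sec:sieve}

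\subsection{Large deviations}\label{ss:deviations}
We first treat a single block, by splitting it at random.

\begin{lemma}\label{lem:oneblock}
There is a constant $C_2=C_2(k,n)\ge8$ with the following property. In the notation of \S\ref{sec:moments}, let $\cP$ be a block, let $\bB\ge\bb(P^{r+n})$ and let $V>0$. Then
\[
\#\Big\{\x\in\cB(\bB):\Big|\sum_{\p\in\cP}f_\p(\x)\Big|\ge V\Big\}\ll\Big(\frac{C_2r^3P}{V^2}\Big)^r\vol\bB .
\]
\end{lemma}

\begin{proof}
Call the set $E$. As $\#\cB(\bB)\ll\vol\bB$, we may assume that $V^2\ge8r^2P$. Assign the primes of $\cP$ independently and uniformly to $r$ blocks $\cP_1,\dots,\cP_r$. For $\x\in E$, the sum of $f_\p(\x)$ over $\cP_\nu$ has mean of modulus at least $V/r$ and variance at most $P/r$. By Chebyshev's inequality, the probability that one of these $r$ sums has modulus less than $V/(2r)$ is at most $4r^2P/V^2\le\frac12$. Hence there is a partition for which
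\[
W_1(\x)\cdots W_r(\x)\ge\Big(\frac{V^2}{4r^2P}\Big)^r
\]
holds for at least half of the $\x\in E$. Now apply Theorem \ref{thm:moment}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deviations}]
Let $C$ be sufficiently large. We may assume that $(\log Q)^C\le P\le Q^{1/m}$, since otherwise the claimed bound is at least $\vol\bB$. Put
\[
r=\Big\lfloor\frac{\log Q}{\log P}\Big\rfloor-n\ge1,\qquad\lambda=\frac Q{B_0}\ge1 .
\]
Then $P^{r+n}\le Q<P^{r+m}$. Moreover $B_i\ge B_1=\lambda Q$ for $i\ge1$. So $\bB\ge\bb(Q)$, and this remains true after any permutation of $B_1,\dots,B_n$.

We decompose each $f_\p$ into admissible pieces. For $\mathbf y\in\F_\p^n$ let $g_0(\mathbf y)=f_\p(1:\mathbf y)$, and let $g_i$ be the average of $g_0$ over $y_1,\dots,y_i$. Then $g_n$ is constant. As $f_\p$ has mean zero and a hyperplane has at most $2N\p^{n-1}$ points, we have $|g_n|\le2/N\p$. For $1\le i\le n$ and $\x\in\F_\p^m$ define
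\[
f_\p^{(i)}(\x)=\tfrac12(g_{i-1}-g_i)(x_1/x_0,\dots,x_n/x_0)
\]
if $x_0\ne0$, and $f_\p^{(i)}(\x)=0$ otherwise. This function becomes admissible when the coordinates $x_1$ and $x_i$ are exchanged. If $\x\in\cB(\bB)$ then $x_0$ is non-zero of norm at most $Q$, so it has $O(\log Q)$ prime divisors. As also $\sum_{N\p\le P}1/N\p\ll\log Q$, we get
\begin{equation}\label{eqn:decomposition}
\sum_{N\p\le P}f_\p(\x)=2\sum_{i=1}^n\sum_{N\p\le P}f_\p^{(i)}(\x)+O(\log Q).
\end{equation}
The error term is at most $\frac12P^\sigma$ in modulus, because $P^\sigma\ge(\log Q)^{C/2}$.

Cover $[2,P]$ by $O(\log Q)$ intervals $[P',(1+1/r)P']$ with $2\le P'\le P$. Each contains the norms of $O(P')$ primes. Thus the primes of norm at most $P$ can be partitioned into $O(\log Q)$ sets $\cP$, each of which is as in Definition \ref{def:block} for some parameter $P'\le P$. If $\x$ is counted in the theorem, then by \eqref{eqn:decomposition} there are $i$ and $\cP$ with
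\[
\Big|\sum_{\p\in\cP}f_\p^{(i)}(\x)\Big|\gg\frac{P^\sigma}{\log Q}.
\]
We apply Lemma \ref{lem:oneblock}, with $P'$ in place of $P$, to each pair $(i,\cP)$. Since $r\ll\log Q$, the number of $\x$ is
\[
\ll(\log Q)^{O(r)}P^{(1-2\sigma)r}\vol\bB\le(\log Q)^{O(r)}P^mQ^{1-2\sigma}\vol\bB .
\]
As $r\le\log Q/\log P$, this proves the theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lopsided}}
We may assume that $Q$ is large. Take $P=\cL(Q)$, so that $Q^{\log\log Q/\log P}=\cL(Q)$, and let $f_\p=\omega_\p-\mathbf 1_{\Omega_\p}$. If $\x$ is counted in the theorem, then \eqref{eqn:density} gives
\[
\sum_{N\p\le P}f_\p(\x)\ge\sum_{N\p\le P}\omega_\p-O(\log Q)\ge\frac P{(\log P)^2}.
\]
Apply Theorem \ref{thm:deviations} with $\sigma=1-2\log\log P/\log P$. Since $Q^{2-2\sigma}\le\cL(Q)^4$, the result follows. \qed

\medskip

The small primes are essential here, and some power of $P$ is needed in Theorem \ref{thm:deviations}.

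\begin{example}\label{ex:primes}
Let $k=\Q$, $n\ge2$ and $16\le P\le B$. Let $S$ be the union of the hyperplanes $ux_0=vx_1$, where $1\le u,v\le\sqrt P/2$ are coprime. There are at most $P/4$ of these, so $S$ omits at least half of $\P^n(\F_p)$ for every $p\ge P/2$. On the other hand, considering $(vy:uy:x_2:\dots:x_n)$ with $1\le y\le B/\sqrt P$ shows that $S$ has $\gg B^n\sqrt P$ points of height at most $B$. Taking $P=B$, we see that the large sieve bound of level $B$, which would give $O(B^{n+1+\epsilon}/\sum_{p\le B}\omega_p)$, is false.
\end{example}

\subsection{Proof of Theorem \ref{thm:main}}
We project $S$ to $\P^s$ at random, and control the fibres by the idea of the larger sieve \cite{Gallagher}. Let $B$ be large and let $S(B)$ be the set of points of $S$ of height at most $B$. For each $x\in S(B)$ fix a representative $\x\in\O_k^m$ with $\|x_i\|\ll B$. Put $R=(\log B)^2$. Let $\mathcal R$ be the set of primes of norm at most $R$ at which the hypothesis holds. Then $\#\mathcal R/\log B\to\infty$.

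Let $\Pi$ be an $(s+1)\times m$ matrix whose entries are chosen independently and uniformly from $\{a\in\O_k:\|a\|\le R\}$. For $\p\in\mathcal R$, each entry lies in a given class modulo $\p$ with probability $O(1/N\p)$. Two uniformly random vectors in $\F_\p^{s+1}$ are linearly dependent with probability at most $2N\p^{-s}$. Hence, for distinct $\xi,\xi'\in\P^n(\F_\p)$, the vectors $\Pi\xi$ and $\Pi\xi'$ (defined up to scalars) are dependent with probability $O(N\p^{-s})$.

For $x\in S(B)$, let $\nu_\p(x)$ be the number of $\xi\in S_\p$ such that $\Pi\xi$ and $\Pi(x\bmod\p)$ are dependent. As $\#S_\p\le N\p^s$, its expectation is at most an integer $K=K(k,n)$. Call $x$ \emph{good} if $\Pi\x\ne0$ and $\sum_{\p\in\mathcal R}\nu_\p(x)\le4K\#\mathcal R$. The first condition fails with probability $O(1/R)$ and the second with probability at most $\frac14$. So we may fix $\Pi$ such that at least half of the points of $S(B)$ are good.

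We claim that at most $8K$ good points have the same image in $\P^s(k)$. Suppose that there are $8K+1$ such points, and let $x$ be one of them. Their reductions modulo $\p$ are all counted by $\nu_\p(x)$, and $\nu_\p(x)\le8K$ for at least half of the $\p\in\mathcal R$. Modulo each of these primes, two of the points coincide. But two distinct points of $S(B)$ coincide modulo only $O(\log B)$ primes, since these all divide a non-zero $2\times2$ minor of norm $O(B^2)$. Thus $\#\mathcal R\ll\log B$, which is a contradiction.

It remains to count the vectors $\mathbf y=\Pi\x\in\O_k^{s+1}$ for good $x$. They are non-zero and satisfy $\|y_i\|\ll RB$. If the hypothesis holds at $\p$, let $\Omega_\p\subset\P^s(\F_\p)$ be the complement of $\{\Pi\xi:\xi\in S_\p,\ \Pi\xi\ne0\}$, which has density at least $\delta$. Otherwise let $\Omega_\p=\emptyset$. Then \eqref{eqn:density} holds uniformly in $\Pi$, and $\mathbf y\bmod\p\notin\Omega_\p$ whenever $\mathbf y\not\equiv0\bmod\p$. We apply Theorem \ref{thm:lopsided} on $\P^s$, with each coordinate in turn in the role of $x_0$. By its proof the implied constant is independent of $\Pi$, and we get $\#S(B)\ll(RB)^s\cL(B)^{O(1)}$. As $R\ll\cL(B)$, the theorem follows. \qed

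\subsection{Equidistribution}
Apply Theorem \ref{thm:deviations} to a cube of side $\asymp B$, with each coordinate in turn in the role of $x_0$. If $A$ is large in terms of $k,n,\epsilon$ and $(\log B)^A\le P\le B^{1/A}$, we obtain
\begin{equation}\label{eqn:projective}
\#\Big\{x\in\P^n(k):H(x)\le B,\ \Big|\sum_{N\p\le P}f_\p(x)\Big|\ge P^\sigma\Big\}\ll_{k,n,\epsilon}B^{n+2-2\sigma+\epsilon}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:equi}]
We may assume that $\epsilon<\eta/2$ and $A\ge1/\epsilon$. Let $e_\p(\xi)\in\{\pm1\}$ be the sign of the difference in the statement, let $\mu_\p$ be the mean of $e_\p$, and put $f_\p=\frac12(e_\p-\mu_\p)$. The quantity to be estimated equals
\[
\frac2{\#S}\sum_{x\in S}\sum_{N\p\le P}f_\p(x).
\]
Take $\sigma=1-\eta/2+\epsilon$. By \eqref{eqn:projective}, the inner sum is at most $P^\sigma$ for all but $O(B^{-\epsilon}\#S)$ points. For those points it is $O(P)$, and $PB^{-\epsilon}\le1$.
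\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:traces}]
Let $\pi:\mathcal U\to\Spec\O_k[1/\ell]$ be the structure map. The sheaves $R^i\pi_!\mathcal F$ are constructible, so the groups $H^i_c(\mathcal U_{\overline{\F}_\p},\mathcal F)$ have bounded dimension. For $i=2n$ they vanish for almost all $\p$, since the generic stalk is a twist of the space of geometric coinvariants. By Deligne \cite[Thm.~3.3.1]{Deligne}, the weights of $H_c^i$ are at most $w+i$. The trace formula then shows that the mean $\mu_\p$ of $\tr_\p$ is $O(N\p^{-1/2})$. Thus $\sum_{N\p\le P}|\mu_\p|=o(P^{1/2})$.

Put $f_\p=(\tr_\p-\mu_\p)/(2\operatorname{rank}\mathcal F)$. For large $B$, every point counted in the corollary has $|\sum_{N\p\le P}f_\p(x)|\ge P^{\sigma-\epsilon}$. There are $O(B^{n+2-2\sigma+3\epsilon})$ such points, by \eqref{eqn:projective} if $\sigma-\epsilon\ge\frac12$ and trivially otherwise. Now rescale $\epsilon$.
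\end{proof}

\section{Weighted projective stacks}\label{sec:WPS}

The stack $\P(\ba)$ is the quotient of $\A^m\setminus\{0\}$ by the action $c\cdot\x=(c^{a_0}x_0,\dots,c^{a_n}x_n)$ of $\mathbb G_{\mathrm m}$. Its height is
\[
H_\ba(\x)=\prod_\p N\p^{-\min_i\lfloor v_\p(x_i)/a_i\rfloor}\prod_\iota\max_i|\iota(x_i)|^{1/a_i}.
\]
A point of height at most $B$ has a representative $\x\in\O_k^m$ with $\|x_i\|\ll B^{a_i}$, and there are $\asymp B^{|\ba|}$ such points; see \cite{Darda} and \cite[\S\S2--3]{CLR}. A morphism $\mathcal Y\to\P(\ba)$ from a finitely presented integral stack is \emph{thin} if it is representable, generically finite onto its image, and not birational. A set is thin if it is covered by the images of the rational points under finitely many thin morphisms \cite[\S2.2]{CLR}.

\subsection{A weighted sieve}

\begin{lemma}\label{lem:weighted}
For each $\p$ let $\Omega_\p\subset\F_\p^m$ be stable under the weighted action of $\F_\p^\times$, and suppose that the densities $\omega_\p$ of these sets satisfy \eqref{eqn:density}. Then for $B\ge16$ we have
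\[
\#\{\x\in\O_k^m:\|x_i\|\le B^{a_i}\text{ for all }i,\ \x\bmod\p\notin\Omega_\p\text{ for all }\p\}\ll B^{|\ba|-1}\cL(B)^C,
\]
where $C$ depends only on $k$ and $\ba$.
\end{lemma}

\begin{proof}
Introduce $|\ba|+2$ variables $y,z,u_{ij}$, and let $\Phi=(\Phi_0,\dots,\Phi_n)$, where
\[
\Phi_i=\sum_{j=0}^{a_i-1}u_{ij}y^jz^{a_i-1-j}.
\]
Since $\Phi_i$ is a form of degree $a_i$, the conditions $y\ne0$ and $\Phi\in\Omega_\p$ define a subset $\Omega_\p'\subset\P^{|\ba|+1}(\F_\p)$. For $y=1$ and any $z$, the map $\Phi$ is linear and surjective in the $u_{ij}$. Hence $\Omega_\p'$ has density at least $\omega_\p/2$.

Let $B$ be large. By M\"obius inversion, there are $\gg B^2$ coprime pairs $(y,z)\in\O_k^2$ with $\|z\|\le B$ and $\frac12B^{1/d}\le|\iota(y)|\le B^{1/d}$ for all $\iota$. For such a pair, every $x\in\O_k$ with $\|x\|\ll B^a$ can be written as $\sum_{j<a}u_jy^jz^{a-1-j}$ with $u_j\in\O_k$ and $\|u_j\|\ll B$. Indeed, this is clear for $a=1$. For $a>1$, choose $u_0$ with $u_0z^{a-1}\equiv x\bmod y$ and $\|u_0\|\ll B$, and apply induction to $(x-u_0z^{a-1})/y$.

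So each $\x$ that we are counting has $\gg B^2$ integral preimages under $\Phi$ with $y\neq0$ in a cube of side $O(B)$. These avoid $\Omega_\p'$ for all $\p\nmid y$. By Theorem \ref{thm:lopsided}, there are $O(B^{|\ba|+1}\cL(B)^C)$ such vectors in all.
\end{proof}

\subsection{Proof of Corollary \ref{cor:thin}}
We use the following theorem of Serre \cite[\S13.2, Thm.~5]{Serre}, in the form given in \cite[Lem.~4.1]{CLR}. If $Z\to\A^m_{\O_k}$ is a finite non-birational morphism from an integral scheme, then there are a finite Galois extension $L/k$ and a constant $c<1$ such that the image of $Z(\F_\p)$ has at most
\begin{equation}\label{eqn:modp}
cN\p^m+O(N\p^{m-1/2})
\end{equation}
elements for every $\p$ which splits completely in $L$.

As in \cite[\S4]{CLR}, it suffices to treat the image $S$ of $\mathcal Y(k)$ under a single thin morphism. Its base change $Y\to\A^m\setminus\{0\}$ has integral source, because $Y$ is a $\mathbb G_{\mathrm m}$-torsor over $\mathcal Y$. Let $E$ be the set of non-zero $\x\in\O_k^m$ which represent a point of $S$. These vectors lift to $Y(k)$.

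If the morphism is not dominant, then $E$ lies in a hypersurface. Otherwise it has degree at least $2$, and we let $Z$ be the normalisation of $\A^m_{\O_k}$ in the function field of $Y$. Outside a hypersurface, every point of $E$ lifts to $Z(k)$, and hence to $Z(\O_k)$ by finiteness. In both cases the size of the reduction of $E$ modulo $\p$ is bounded by \eqref{eqn:modp} for a set of primes of positive density. As $E$ is stable under the weighted action of $\O_k\setminus\{0\}$, its reduction is stable under that of $\F_\p^\times$. Lemma \ref{lem:weighted}, applied to the complements of these reductions, gives the stated bound. It answers the question of \cite{CLR} positively when $\min_ia_i=1$.

Now suppose that $a_0=\min_ia_i\ge2$. The morphism
\[
\P(1,a_1,\dots,a_n)\to\P(\ba),\qquad(y,x_1,\dots,x_n)\mapsto(y^{a_0},x_1,\dots,x_n)
\]
is representable and finite of degree $a_0$, so it is thin. It preserves heights and is at most $a_0$-to-one on rational points. Its image therefore has $\gg B^{|\ba|-a_0+1}$ points of height at most $B$, and the answer to the question is negative. \qed

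\end{document}
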